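\documentclass[final]{siamltex}
\usepackage{amsmath,amssymb}
\newtheorem{remark}{Remark}[section]
\def\R{\mathbf{R}}
\def\C{\mathbf{C}}
\def\p{\partial}
\def\nab{\nabla}
\def\Div{\operatorname{div}}
\def\curl{\operatorname{curl}}
\def\ub{\bar u}
\def\bp{\mathbf{p}}
\def\bm{\mathbf{m}}
\def\cA{\mathcal{A}}
\def\cE{\mathcal{E}}
\def\cJ{\mathcal{J}}
\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}
\def\cT{\mathcal{T}}
\def\cX{\mathcal{X}}
\def\eps{\varepsilon}

\begin{document}
\title{On weakly harmonic maps into the sphere with compact support
and the failure of unique continuation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A nonconstant weakly harmonic map from $\R^3$ into the round sphere $S^2$ is
constructed which has finite energy and is constant outside a ball. Unique
continuation therefore fails for weakly harmonic maps into spheres whenever the
domain has dimension at least three and the sphere has dimension at least two.
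More generally, every measurable map from a bounded open subset of $\R^3$ into
$S^2$ is shown to be an $L^2$-limit of weakly harmonic maps which are constant
near the boundary. The proof uses the wedge product form of the equation and the
pairing of $u\wedge\nab u$ with a divergence-free tensor field. Adding this
pairing to the energy leaves the equation unchanged, but makes the minimizers
respond like a medium of lower conductivity. An iteration then joins two
different harmonic maps exactly across a spherical shell.
\end{abstract}

\pagestyle{myheadings}
\thispagestyle{plain}
\markboth{WEAKLY HARMONIC MAPS WITH COMPACT SUPPORT}
{WEAKLY HARMONIC MAPS WITH COMPACT SUPPORT}

\section{Introduction}\label{sec-1}

Let $\Omega\subset\R^m$ be open and let $S^d$ be the unit sphere of $\R^{d+1}$.
A map $u\in H^1_{\rm loc}(\Omega,S^d)$ is {\em weakly harmonic} if
\begin{equation}\label{e1.1}
-\Delta u=|\nab u|^2u
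\end{equation}
in the sense of distributions. This is the Euler-Lagrange equation of the
Dirichlet energy $E(u):=\int|\nab u|^2\,dx$ for variations of the values of $u$.
A weakly harmonic map is {\em stationary} if it is also critical for variations
of the independent variable.

Smooth harmonic maps are rigid in three classical ways. A harmonic map on a
connected domain which is constant on an open subset is constant \cite{Sa}; this
is the {\em unique continuation property}. A harmonic map of finite energy on
$\R^m$, $m\ge3$, is constant \cite{GRSB}. So is a harmonic map on a ball with
constant boundary values \cite{KW}. Unique continuation extends to stationary
maps, because their singular set is too small to disconnect the domain \cite{Ev},
and the Liouville theorem extends to them by the monotonicity formula \cite{Pr}.
For $m=2$ all weakly harmonic maps are smooth \cite{He}.

For $m\ge3$ general weak solutions are much less understood. Bethuel, Brezis and
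Coron \cite{BBC} produced many of them by minimizing modified energies (see also
\cite{GMS,HLP}). Rivi\`ere \cite{Ri} proved that every nonconstant smooth map
$\p B^3\to S^2$ has a weakly harmonic extension which is discontinuous
everywhere, and Pakzad \cite{Pa} found infinitely many extensions of nonconstant
data in higher dimensions. These constructions insert singularities at points
where the gradient does not vanish, so they give nothing for constant data. That
case was settled only recently by Ziener \cite{Zi}, who constructed a nonconstant
weakly harmonic map $B^3\to S^2$ with constant trace.

A constant trace does not allow one to continue the map by a constant. For that,
the normal component of $u\wedge\nab u$ has to vanish on the boundary as well,
and the problem becomes overdetermined. As far as we know, it has remained open
whether weakly harmonic maps into spheres have the unique continuation property.
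For the linear equation $-\Delta u=Vu$ with $V\in L^1$, Kenig and Nadirashvili
\cite{KN} found a solution with compact support. In \eqref{e1.1}, however, the
potential is determined by the solution.

The goal of this paper is to answer the question in the negative, in the
following strong form.

\begin{theorem}\label{thm1.1}
Let $\Omega\subset\R^3$ be a bounded open set, let $v:\Omega\to S^2$ be
measurable, and let $\bp\in S^2$ and $\eps>0$. Then there is a weakly harmonic
map $u\in H^1_{\rm loc}(\R^3,S^2)$ such that $u=\bp$ outside a compact subset of
$\Omega$ and $\|u-v\|_{L^2(\Omega)}<\eps$.
\end{theorem}

\begin{corollary}\label{cor1.2}
{\rm (i)} There are nonconstant weakly harmonic maps $\R^3\to S^2$ of arbitrarily
small energy which are constant outside the unit ball.

{\rm (ii)} Weakly harmonic maps from connected open subsets of $\R^m$ into $S^d$
have the unique continuation property if and only if $m\le2$ or $d=1$.
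\end{corollary}

A single map thus violates all three rigidity statements, and the existence
result of \cite{Zi} follows on every domain in $\R^3$.

Let us describe the method. We take one device from the work of Barrett, Feng
and Prohl \cite{BFP} on $p$-harmonic map heat flows. This is the wedge
product technique, which goes back to Chen \cite{Ch} and Shatah \cite{Sh}. It
replaces \eqref{e1.1} by the conservation law $\Div(u\wedge\nab u)=0$, which
survives weak limits. We also pair $\nab u$, through the wedge product,
with a tensor field $\cA$ whose divergence is under control. In \cite{BFP} similar
pairings give a meaning to the equation for $BV$ maps. Here they serve to
construct solutions. We choose the divergence-free field
$\cA=\nab\zeta\times\nab u$, where $|\nab\zeta|\le1$, and minimize
\begin{equation}\label{e1.2}
G_\lambda(u):=\int\bigl\{|\nab u|^2+\lambda\,(\nab\zeta\times\nab u):(u\wedge\nab u)\bigr\}\,dx,
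\qquad 0<\lambda<1 .
\end{equation}
The conserved current of $G_\lambda$ is $u\wedge\nab u+\lambda\cA$, so the
minimizers are weakly harmonic for every choice of $\zeta$. The added term is the
null Lagrangian of \cite{BCL,BBC}, and it is known from \cite{BBC,HLP,Ri} that
dipoles can lower energies of this type.

The new point is to determine the resulting minimizers with high accuracy. We let
$|\nab\zeta|=1$ on many small flat lenses of total volume $\sigma$, and take
$\lambda$ close to $1$. Away from the lenses the minimizer then behaves like a
harmonic map in a medium whose conductivity has been lowered by a prescribed
Hermitian matrix of size $\sigma$. The error is smaller than $\sigma$ by a power
of $\sigma$, and the cost in energy is also a positive power of $\sigma$. This
lets us replace a mismatch between two harmonic maps on a shell by two much
smaller mismatches on two thinner shells. Conductivity can only be lowered, so at
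each stage we keep a reserve of the right sign, as Nash does with short
embeddings \cite{Na}. In the limit the two maps are joined exactly.

We apply this to a solution of finite energy whose far field is a dipole. The
outcome is a ``cell'' which can be implanted in any slowly varying harmonic map
with values in a great circle. Outside the cells the problem is linear, and we
cancel the far field with infinitely many cells accumulating on a sphere. This
last step is in the spirit of Wolff's series of simple fractions with vanishing
sum \cite{Wo}.

Section \ref{sec-2} fixes the notation and recalls some known facts. The solution
of finite energy is built in Section \ref{sec-3}. Section \ref{sec-4} treats the
linearized conservation law on a thin shell, and Section \ref{sec-5} analyzes the
minimizers of \eqref{e1.2}. The iteration is carried out in Section \ref{sec-6}.
Section \ref{sec-7} contains the proofs of Theorem \ref{thm1.1} and Corollary
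\ref{cor1.2}.

\section{Preliminaries}\label{sec-2}

From now on $m=3$ and $d=2$. The vector product is written $\wedge$ in the target
and $\times$ in the domain, and $x=r\omega$ with $r=|x|$. A tensor field
$F=(F_1,F_2,F_3)$ has columns in the target space $\R^3$. We put
$\Div F=\sum\p_jF_j$ and $F:F'=\sum F_j\cdot F'_j$, and
\[
J(u):=u\wedge\nab u,\qquad
(e\times\nab u)_j:=\sum_{k,l}\epsilon_{jkl}\,e_k\,\p_lu\quad(e\in\R^3).
\]
The {\em flux} of $F$ through a sphere centered at the origin is
$\int_{|x|=r}F\omega\in\R^3$. The flux of a map $u$ is that of $J(u)$. A vector
or tensor field is {\em tangent} along $u$ if its values, or its columns, are
orthogonal to $u$. We set
\[
\bp:=(0,0,1),\qquad \gamma(\theta):=(\sin\theta,0,\cos\theta).
\]
Then $J(\gamma(\theta))=(0,1,0)\otimes\nab\theta$, so $\gamma(\theta)$ is
harmonic when the real function $\theta$ is.

The first lemma summarizes the wedge product technique (cf. \cite{BFP,Ch,Sh}).

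\begin{lemma}\label{lem2.1}
{\rm (i)} A map $u\in H^1_{\rm loc}(\Omega,S^2)$ is weakly harmonic if and only
if $\Div J(u)=0$. It suffices that this holds outside a finite union of segments.

{\rm (ii)} If $u_k\to u$ weakly in $H^1_{\rm loc}(\Omega,S^2)$ and
$\Div J(u_k)\to0$ as distributions, then $u$ is weakly harmonic.
\end{lemma}

The last assertion of (i) holds because $J(u)\in L^2_{\rm loc}$ and segments have
zero capacity. The second lemma is the small energy regularity theorem
\cite{SU,Sc,Ev}.

\begin{lemma}\label{lem2.2}
There are constants $\eps_0>0$ and $C_k$ with the following property. If
$u:B_\rho\to S^2$ is stationary, in particular if it is energy minimizing, and
$\eps:=\rho^{-1}\int_{B_\rho}|\nab u|^2\le\eps_0$, then $u$ is smooth in
$B_{\rho/2}$ and $\rho^k|\nab^ku|\le C_k\sqrt\eps$ there for all $k\ge1$.
\end{lemma}

We also need some algebra. Let $e$ be a unit vector, and use positively oriented
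orthonormal coordinates whose third axis is $e$. The vector field $D(u)$ of
\cite{BCL} is defined by $D(u)\cdot e=u\cdot(\p_1u\wedge\p_2u)$. It satisfies
$2|D(u)|\le|\nab u|^2$ and $(e\times\nab u):J(u)=-2D(u)\cdot e$, and
$\Div D(u)=0$ if $u$ is smooth. Put
\[
q_e(u):=|\p_1u+u\wedge\p_2u|^2,\qquad
J_e(u):=(u\wedge\p_1u-\p_2u,\ u\wedge\p_2u+\p_1u,\ 0).
\]
Then $|J_e(u)|^2=2q_e(u)$ and
\begin{align}
|\nab u|^2-2D(u)\cdot e&=|\p_eu|^2+q_e(u),\label{e2.1}\\
J(u)+e\times\nab u&=(u\wedge\p_eu)\otimes e+J_e(u).\label{e2.2}
\end{align}
Let $\cE$ consist of the $18$ unit vectors along the coordinate axes and along
the diagonals of the coordinate planes. For $c\in\R^\cE$ we write
\[
J_c(u):=\frac1{12}\sum_{e\in\cE}c_eJ_e(u).
\]

\begin{lemma}\label{lem2.3}
Each $J_c(u)$ is tangent and satisfies $J_c(u):\nab u=0$. If all $c_e=1$, then
$J_c(u)=J(u)$. Conversely, if $\nab u\ne0$ and $F$ is tangent with $F:\nab u=0$,
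then $F=J_c(u)$ for some $c$ which depends continuously on $(u,\nab u,F)$ and
satisfies $|c|\le C_0|F|/|\nab u|$, with an absolute constant $C_0$.
\end{lemma}

\begin{proof}
Regard $T_uS^2$ as a complex line with $i\xi=u\wedge\xi$, and $a:=\nab u$ as an
element of $\C^3$. Then $J_e(u)=iH_ea$, where in the above coordinates
\[
H_e=\begin{pmatrix}1&i&0\\-i&1&0\\0&0&0\end{pmatrix}.
\]
We have $H_e+H_{-e}=2(I-e\otimes e)$, while $H_e-H_{-e}$ is imaginary and depends
linearly and injectively on $e$. Hence the matrices $H_e$, $e\in\cE$, span the
Hermitian matrices over $\R$, and their sum is $12I$. This gives the first two
assertions. For the converse write $F=iP$. The condition $F:\nab u=0$ says that
$a^*P$ is real. Therefore
\[
H:=\frac{Pa^*+aP^*}{|a|^2}-\frac{(a^*P)\,aa^*}{|a|^4}
\]
is Hermitian and $Ha=P$. We expand $H$ in the $H_e$ by a fixed linear rule.
\end{proof}

\section{Existence of an entire solution of finite energy}\label{sec-3}

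In this section we force a symmetric map to take the value $-\bp$ on thin wires,
and then let the wires shrink. Symmetry and concentration of energy are also
themes of \cite{Zi}, and this section should be compared with that paper. We give
a full proof, since we need a solution on $\R^3$ with a particular behavior at
infinity.

\begin{theorem}\label{thm3.1}
For every sufficiently large integer $n$ there is a weakly harmonic map
$U:\R^3\to S^2$ of finite energy, smooth outside a ball, such that
\begin{equation}\label{e3.1}
|\nab^k(U-\gamma(\Theta_0))|\le C_k\,r^{-n-k}\qquad\mbox{for large $r$ and all }k\ge0 .
\end{equation}
Here $\Theta_0$ is a finite sum of homogeneous harmonic functions, is odd in
$x_3$, and satisfies $\Theta_0=\mu_0x_3/r^3+O(r^{-3})$ with $\mu_0>0$.
\end{theorem}

\begin{proof}
There are three steps.

\medskip
{\em Step 1: A constrained problem.}
Let $\phi$ be the angle around the $x_3$-axis. We use the reflection in the
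horizontal plane $\{x_3=0\}$ and the reflections in the $n$ vertical planes on
which $\sin n\phi=0$. Call $u$ {\em symmetric} if the horizontal reflection
changes only the sign of $u_1$, and each vertical reflection changes only the
sign of $u_2$. Let $W$ be the union of the $2n$ segments
$\{x_3=0,\ \sin n\phi=0,\ \frac14\le r\le\frac12\}$, and let $W_\rho$ be its closed
$\rho$-neighborhood. For small $\rho$ we minimize $E$ among symmetric maps with
$u-\bp\in L^6(\R^3)$ and $u=-\bp$ on $W_\rho$.

Let $t$ be the distance to the horizontal unit circle. Take cutoff functions
$\chi_1(r)$, equal to $0$ for $r\le\frac23$ and to $1$ for $r\ge\frac34$, and
$\chi_2(t)$, equal to $1$ for $t\le\frac18$ and to $0$ for $t\ge\frac14$. The map
$Y/|Y|$ with
\[
Y:=\bigl(\chi_1x_3,\ n^{-1}\chi_2\sin n\phi,\ r^2-1\bigr)
\]
is admissible. Near the circle $|\nab Y|\le C$ and $|Y|\ge c(t+|\sin n\phi|/n)$,
and at infinity $\nab(Y/|Y|)=O(r^{-2})$. Hence a minimizer $u^\rho$ exists and
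\begin{equation}\label{e3.2}
E(u^\rho)\le C\log n
\end{equation}
with an absolute constant $C$. Replacing $u_1^\rho$ by
$\operatorname{sign}(x_3)|u_1^\rho|$, we may assume $x_3u_1^\rho\ge0$. Averaging
test fields over the finite symmetry group shows that $u^\rho$ is weakly harmonic
and stationary in $\R^3\setminus W_\rho$.

\medskip
{\em Step 2: Passing to the limit as $\rho\to0$.}
A subsequence converges weakly to a symmetric map $U$ with $U-\bp\in L^6$ and
$x_3U_1\ge0$. By Lemma \ref{lem2.1}, $U$ is weakly harmonic in $\R^3$.

To see that $U$ is not constant, consider the $2n$ disjoint cylinders of radius
$1/(10n)$ around the segments, with polar coordinates $(t,\alpha)$ in the cross
sections. On each circle $t=\mbox{const}$, the first two components of $u=u^\rho$
have mean zero by symmetry. Hence
$\int|\p_\alpha u|^2d\alpha\ge\int(1-u_3^2)\,d\alpha$. Since
$|\p_tu_3|\le|\p_tu|(1-u_3^2)^{1/2}$, the energy in one cylinder is at least
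$2\int|\p_tu_3|\,dt\,d\alpha\,dl$, where $l$ is the axial variable. As $u_3=-1$
near the axis, \eqref{e3.2} shows that the mean value of $1+u_3$ over the
cylinders is at most $Cn^{-1}\log n$. The same holds for $U$. So $U\not\equiv\bp$
when $n$ is large.

\medskip
{\em Step 3: The behavior at infinity.}
By Lemma \ref{lem2.2}, applied to $u^\rho$, and since $U-\bp\in L^6$, the map $U$
is smooth for large $r$ and $|\nab^k(U-\bp)|\le C_kr^{-k-1/2}$ there.

The component $U_2$ is odd under $n$ reflections, so it contains only spherical
harmonics of degree at least $n$. Put $y(r):=\|U_2(r\,\cdot)\|_{L^2(S^2)}$. From
\eqref{e1.1} and $|\nab U|^2=O(r^{-3})$ we get $y''+2y'/r\ge n^2y/r^2$ for large
$r$, wherever $y>0$. The function $r^{-n}$ satisfies the opposite inequality and
$y\to0$, so $y\le Cr^{-n}$. Interior estimates give $\nab^kU_2=O(r^{-n-k})$.

Write $U=(\cos\psi\sin\theta,\sin\psi,\cos\psi\cos\theta)$ with $\theta,\psi\to0$
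at infinity. The second component of $\Div J(U)=0$ is
$\Div(\cos^2\psi\,\nab\theta)=0$. Hence $\nab^k\Delta\theta=O(r^{-2n-2-k})$. The
multipole expansion of the Newtonian potential now gives a finite sum $\Theta_0$
of decaying homogeneous harmonic functions with
$\nab^k(\theta-\Theta_0)=O(r^{-n-k})$. This proves \eqref{e3.1}. Since $\theta$
is odd in $x_3$, we may take $\Theta_0$ odd, and then
$\Theta_0=\mu_0x_3/r^3+O(r^{-3})$ for some $\mu_0$.

If $U_1\equiv0$, then $U_2\nab U_3-U_3\nab U_2$ is a square integrable field with
zero divergence and zero curl. It therefore vanishes and $U$ is constant, which
we have excluded. So $U_1$ is a nontrivial nonnegative superharmonic function in
$\{x_3>0\}$. By the strong minimum principle and Hopf's lemma, $U_1\ge cx_3/r^3$
on a large hemisphere with $c>0$. By comparison the same holds outside that
hemisphere. Thus $\mu_0>0$.
\end{proof}

\section{The linearized conservation law on a thin shell}\label{sec-4}

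\subsection{Setting}\label{sec-4.1}
Let $A(R,t):=\{|r-R|<t\}$. For $R\in[\frac12,\frac32]$ and small $s>0$ we write
\[
A:=A(R,4s),\qquad S:=A(R,s),\qquad \Sigma^\pm:=\{r=R\pm4s\}.
\]
We fix a smooth function $\chi(r)$ which is $0$ for $r\le R-s/2$ and $1$ for
$r\ge R+s/2$, with $|\chi^{(k)}|\le C_ks^{-k}$.

Three absolute integers $M$, $k_0$ and $N$ will be used. The integer $M$ is fixed
in the proof of Lemma \ref{lem6.2}, $k_0$ is large in terms of $M$, and $N$ is
large in terms of both.

\begin{definition}\label{def4.1}
Let $\Lambda\ge2$. A smooth harmonic map $\ub:\overline A\to S^2$ is
{\em $\Lambda$-regular} if its flux is zero and
\[
\|\ub\|_{C^{k_0}(A)}\le\Lambda,\qquad |\nab\ub|\ge\Lambda^{-1},\qquad
\int_{|x|=r}|a\wedge\ub|^2\ge\Lambda^{-1}|a|^2
\]
for all $a\in\R^3$ and $|r-R|\le4s$.
\end{definition}

In Sections \ref{sec-4}--\ref{sec-6}, $\ub$ is $2\Lambda$-regular, $\sigma>0$ is a
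parameter, and
\begin{equation}\label{e4.1}
s\le\Lambda^{-N},\qquad \sigma\le s^N,\qquad \tau:=\sigma^{1/100}.
\end{equation}
In these sections $C$ denotes constants bounded by a power of $\Lambda$ whose
exponent depends only on $M$. We write $a\lesssim b$, or $a=O(b)$, if
$|a|\le Cs^{-\kappa}b$ with an exponent $\kappa$ which is {\em independent of $M$
and $N$}. For $N$ large, each of the finitely many quantities of the form $Cs$
that occur is as small as we wish. Likewise a quantity $O(\sigma^\alpha)$, with
fixed $\alpha>0$, is smaller than any given power of $s$.

``Tangent'' now means tangent along $\ub$, and $\eta^T:=\eta-(\eta\cdot\ub)\ub$.
We abbreviate $J=J(\ub)$ and $J_c=J_c(\ub)$, and define
\[
J'(\eta):=\ub\wedge\nab\eta+\eta\wedge\nab\ub,\qquad
\cL\eta:=\Div J'(\eta),\qquad
b(\eta,\varphi):=\int_AJ'(\eta):\nab\varphi .
\]
The linearization of \eqref{e1.1} is
\[
\cJ\eta:=\Delta\eta+|\nab\ub|^2\eta+2(\nab\ub:\nab\eta)\,\ub .
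\]
If $\eta$ is tangent, then so is $\cJ\eta$, and $\cL\eta=\ub\wedge\cJ\eta$. If
$u=\ub+z$ has values in $S^2$, then $2\ub\cdot z=-|z|^2$, and therefore
\begin{equation}\label{e4.2}
J(u)-J=J'(z)+z\wedge\nab z,\qquad J'(z)=J'(z^T)-|z|^2J .
\end{equation}

\subsection{Three linear lemmas}\label{sec-4.2}
The first lemma solves a Cauchy problem to high order.

\begin{lemma}\label{lem4.2}
For $|\rho-R|<4s$ there is a smooth tangent field $\beta_\rho[\ub]$ on
$\overline A$ such that
\[
\beta_\rho=0\ \mbox{ and }\ \p_r\beta_\rho=\p_r\ub\ \mbox{ on }\{r=\rho\},\qquad
\|\beta_\rho\|_{C^4}\le C,\qquad \|\cJ\beta_\rho\|_{C^2}\le Cs^M .
\]
It depends on $\ub$ in a Lipschitz way from $C^{k_0}$ to $C^4$, with constant $C$,
on every subshell containing $\{r=\rho\}$.
\end{lemma}

\begin{proof}
Put $t=r-\rho$ and $\beta_\rho=\bigl(\sum_{j=1}^{M+3}t^jb_j(\omega)\bigr)^T$, where
each $b_j(\omega)$ is orthogonal to $\ub(\rho\omega)$ and
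$b_1=\p_r\ub(\rho\omega)$. For $j\ge2$,
\[
\cJ(t^jb_j)^T=j(j-1)t^{j-2}b_j+\mbox{terms of order }t^{j-1}.
\]
The leading Taylor coefficient of a tangent field is orthogonal to
$\ub(\rho\omega)$. So we can choose $b_2,\dots,b_{M+3}$ in turn so that
$\cJ\beta_\rho$ vanishes to order $M+2$ at $t=0$. Each $b_j$ is a polynomial, with
smooth coefficients, in derivatives of $\ub$ whose order is bounded in terms of
$M$. The assertions follow if $k_0$ is large.
\end{proof}

The second lemma converts an error into a change of conductivity.

\begin{lemma}\label{lem4.3}
Let $f\in C^1(\overline S,\R^3)$ be tangent with $\int_Sf=0$. Then there are a
tangent field $v\in C^1(\overline S,\R^3)$ vanishing on $\p S$, and
$c\in C(\overline S,\R^\cE)$ with $|c|\le Cs^{-2}\|f\|_{C^1}$, such that
\[
1_Sf+\cL(1_Sv)=\Div(1_SJ_c)\qquad\mbox{in }\mathcal D'(A).
\]
\end{lemma}

\begin{proof}
Let $\bar f(\omega):=\int_{R-s}^{R+s}f(t\omega)t^2dt$, solve
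$\Delta_{S^2}g=\bar f$, and put
\[
F:=r^{-2}\Bigl(\int_{R-s}^rf(t\omega)t^2dt-\chi\bar f\Bigr)\otimes\omega
+r^{-1}\chi'\,\nab_{S^2}g .
\]
Then $\Div F=f$, $F=0$ on $\p S$, and $\|F\|_{C^1}\le Cs^{-2}\|f\|_{C^1}$. We now
remove the normal part $h_j:=\ub\cdot F_j$. With the summation convention, let
\[
v:=|\nab\ub|^{-2}h_k\,\ub\wedge\p_k\ub,\qquad
\Gamma_l:=|\nab\ub|^{-2}\epsilon_{lik}\,h_i\,\p_k\ub .
\]
These are tangent and vanish on $\p S$. Writing
$g_{jk}:=|\nab\ub|^{-2}\p_j\ub\cdot\p_k\ub$, we find
\[
\ub\cdot J'(v)_j=-g_{jk}h_k,\qquad
\ub\cdot(\curl\Gamma)_j=-\epsilon_{jkl}\,\p_k\ub\cdot\Gamma_l=-h_j+g_{jk}h_k .
\]
So $\tilde F:=F+J'(v)+\curl\Gamma$ is tangent, and
$\Div(1_S\tilde F)=1_Sf+\cL(1_Sv)$. This divergence is tangent too, which forces
$\tilde F:\nab\ub=0$. Lemma \ref{lem2.3} gives $\tilde F=J_c$ with the stated
bound.
\end{proof}

In Section \ref{sec-5} the boundary values on $\Sigma^-$ will be free to rotate.
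The corresponding test functions are
\[
\cT:=\{\varphi\in C^2(\overline A,\R^3);\ \varphi=0\mbox{ on }\Sigma^+,\
\varphi\mbox{ is constant on }\Sigma^-\}.
\]
The third lemma is a stability estimate for this boundary condition, in the weak
norm $\|\eta\|_*:=\sup\{\int_A\eta\cdot g;\ \|g\|_{C^1(A)}\le1\}$.

\begin{lemma}\label{lem4.4}
Let $\eta\in H^1(A,\R^3)$ be tangent, and let $a\in\R^3$ and $\delta>0$. Suppose
that $|\eta|\le\delta$ on $\Sigma^+$, that $|\eta-a\wedge\ub|\le\delta$ on
$\Sigma^-$, and that $|b(\eta,\varphi)|\le\delta\|\varphi\|_{C^2}$ for all
$\varphi\in\cT$. Then $\|\eta\|_*\lesssim\delta$.
\end{lemma}

\begin{proof}
Let $\cX$ be the space of tangent $H^1$ fields $\psi$ with $\psi=0$ on $\Sigma^+$
and $\psi=a_\psi\wedge\ub$ on $\Sigma^-$ for some $a_\psi\in\R^3$. On $\cX$ we have
\[
\|\psi\|_{L^2}^2\le Cs^2\|\nab\psi\|_{L^2}^2,\qquad
|a_\psi|^2\le C\int_{\Sigma^-}|\psi|^2\le Cs\|\nab\psi\|^2_{L^2}.
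\]
Hence the form
\[
B(\eta,\psi):=\int_A\bigl(\nab\eta:\nab\psi-|\nab\ub|^2\eta\cdot\psi\bigr)
-\int_{\Sigma^-}\eta\cdot(a_\psi\wedge\p_\nu\ub)
\]
is coercive on $\cX$; here $\nu$ is the outer normal of $A$. Let
$\|g\|_{C^1}\le1$. There is $\psi\in\cX$ with $B(\eta',\psi)=\int_A\eta'\cdot g$
for all $\eta'\in\cX$. It solves $\cJ\psi=-g^T$, and Schauder estimates on balls
of radius $s$ give $|a_\psi|+\|\psi\|_{C^2}\lesssim1$.

The function $\varphi:=\ub\wedge\psi+(1-\chi)(a_\psi\cdot\ub)\ub$ lies in $\cT$,
equals $a_\psi$ on $\Sigma^-$, and satisfies $\varphi\wedge\ub=\psi$. For every
tangent $\eta'\in H^1$, integration by parts gives
\[
B(\eta',\psi)=b(\eta',\varphi)
=\int_A\eta'\cdot g+\int_{\p A}\eta'\cdot(\p_\nu\varphi\wedge\ub).
\]
So the boundary integral vanishes for $\eta'\in\cX$. For $\eta'=\eta$ it is
therefore $O(\delta)$, and so is $b(\eta,\varphi)$.
\end{proof}

\section{Minimizers of the perturbed energy}\label{sec-5}

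We now show that a solution $\xi$ of $\cL\xi=\sigma\Div(1_SJ_c)$, with positive
weights $c_e$, is imitated by an exact weakly harmonic map with an error much
smaller than $\sigma$. Let $A':=\{\frac32s<|r-R|<\frac72s\}$.

\begin{theorem}\label{thm5.1}
Let $c:S\to[\frac14,2]^\cE$ be measurable. Let $\xi$ be a Lipschitz tangent field
on $A$ with $\|\xi\|_{C^1(A\setminus\overline S)}\le s^{-2}\sigma$ and
\begin{equation}\label{e5.1}
\Bigl|b(\xi,\varphi)-\sigma\int_SJ_c:\nab\varphi\Bigr|\le\delta\|\varphi\|_{C^2}
\qquad\forall\varphi\in\cT .
\end{equation}
Then there is a weakly harmonic map $u\in H^1(A,S^2)$, smooth and with zero flux
in $A'$, such that
\begin{gather}
\|\nab(u-\ub)\|_{L^2(A)}^2\lesssim\sigma^{1/4},\qquad
\|u-\ub\|^2_{C^3(A')}\lesssim\sigma\tau,\label{e5.2}\\
\|u-\ub-\xi\|_*\lesssim\delta+\sigma\sqrt\tau .\label{e5.3}
\end{gather}
\end{theorem}

\begin{proof}
The proof has five steps.

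\medskip
{\em Step 1: The lenses and the variational problem.}
Partition $S$ into measurable sets $Q$ of diameter at most $\tau$, each containing
a ball of radius comparable to $\tau$. Let the index $i$ run over the pairs
$(Q,e)$ with $e\in\cE$. For each $i$ choose a point in $Q$, in such a way that
the $18$ points in $Q$ have distance comparable to $\tau$ from each other and from
$\p Q$. Near the $i$th point we use positively oriented coordinates $(x',x_3)$
centered there, with third axis $e$. Define a lens and a cylinder by
\[
V_i:=\{|x_3|<\tau(\ell_i-|x'|)\},\qquad Z_i:=\{|x'|<2\ell_i,\ |x_3|<2\ell_i\},
\]
where $\ell_i$ is determined by
\begin{equation}\label{e5.4}
|V_i|=\frac\sigma{12}\int_Qc_e\,dx .
\end{equation}
All $\ell_i$ are comparable to $\ell:=(\sigma\tau^2)^{1/3}$, which is much smaller
than $\tau$. So the $Z_i$ are disjoint subsets of $S$. The unions
$V:=\bigcup V_i$ and $Z:=\bigcup Z_i$ satisfy $|V|\le C\sigma$ and
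$|Z|\le C\sigma/\tau$. In integrals over $V$, the letter $e$ denotes the axis of
the lens in question, and $\nab'$ denotes the derivatives orthogonal to it.

Put $\zeta:=0$ outside $Z$, and
\[
\zeta:=\operatorname{sign}(x_3)\min\bigl\{|x_3|,\ \tau(\ell_i-|x'|)_+,\
\tau(2\ell_i-|x_3|)\bigr\}\qquad\mbox{in }Z_i .
\]
This function is Lipschitz, with $\nab\zeta=e$ in $V$ and $|\nab\zeta|\le\tau$
a.e. outside $V$. Let
\[
G_\lambda(u):=\int_A\bigl\{|\nab u|^2-2\lambda D(u)\cdot\nab\zeta\bigr\}\,dx,
\qquad \lambda:=1-\sigma^{3/4}\tau .
\]
This is the functional \eqref{e1.2}.

Multiply $\xi$ by a cutoff function which is $1$ near $\p A$ and $0$ on $A(R,2s)$,
add $\ub$, and normalize. This gives a map $g:\overline A\to S^2$ with $g=\ub$ on
$S$, $\|g-\ub\|_{C^1}\lesssim\sigma$, and $g=\ub+\xi+O(\sigma^2)$ on $\p A$. Let
\[
\cK:=\{u\in H^1(A,S^2);\ u=g\mbox{ on }\Sigma^+,\ u=\mathsf Rg\mbox{ on }\Sigma^-
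\mbox{ for some }\mathsf R\in SO(3)\}.
\]
This class is weakly closed. The integrand of $G_\lambda$ is a positive definite
quadratic form in $\nab u$, with coefficients continuous in $u$. Hence $G_\lambda$
has a minimizer in $\cK$.

For $\varphi\in\cT$, rotating $u(x)$ with angular velocity $\varphi(x)$ preserves
$\cK$. The corresponding first variation of $G_\lambda$ is
$2\int_A(J(u)+\lambda\nab\zeta\times\nab u):\nab\varphi$. The field
$\nab\zeta\times\nab u=\curl(\zeta\nab u)$ is divergence free and has compact
support in $A$. So every minimizer satisfies
\begin{equation}\label{e5.5}
\int_AJ(u):\nab\varphi=0\qquad\forall\varphi\in\cT .
\end{equation}
That is, it is weakly harmonic and has zero flux. The map $\ub$ also satisfies
\eqref{e5.5}.

\medskip
{\em Step 2: Expanding the energy.}
In this step $u\in\cK$ is arbitrary. Put $z:=u-\ub$ and
\[
X^2:=\int_{A\setminus V}|\nab z|^2+\int_V\bigl(|\p_ez|^2+q_e(u)\bigr).
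\]
Let $X_i^2$ be the contribution of $Z_i$ to $X^2$, and let $z_i$ be the mean of
$z$ over $Z_i\cap\{x_3>\ell_i\}$. Apply Poincar\'e's inequality on that set and
then integrate along lines parallel to $e$. This gives
\begin{equation}\label{e5.6}
\int_{Z_i}|z-z_i|^2\le C\ell^2X_i^2,\qquad \int_{\p V_i}|z-z_i|^2\le C\ell X_i^2 .
\end{equation}

We draw two consequences. First, cutting off $z-z_i$ near each $V_i$ produces a
function $\hat z$ with $\hat z=z$ outside $Z$, $\|\nab\hat z\|_{L^2}\le CX$ and
$\|z-\hat z\|_{L^2}\le C\ell X$. Since $z=O(\sigma)$ on $\Sigma^+$, radial
integration gives
\begin{equation}\label{e5.7}
\int_A|z|^2+s\int_{\Sigma^-}|z|^2\le Cs^2X^2+O(\sigma^2).
\end{equation}
Second, the components orthogonal to $e$ of the unit normal of $\p V_i$ are at
most $\tau$. Let $\Phi$ be a $C^1$ tensor field. Integrating by parts and using
\eqref{e5.6}, we get
$|\int_{V_i}\nab'(z-z_i):\Phi|\le C\tau\ell^{3/2}X_i\|\Phi\|_{C^1}$. Since
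$\sum\ell_i^3\le C\sigma/\tau$,
\begin{equation}\label{e5.8}
\Bigl|\int_V\nab'z:\Phi\Bigr|\le C\sqrt{\sigma\tau}\,X\,\|\Phi\|_{C^1}.
\end{equation}

Let $a$, with $|a|\le\pi$, be the rotation vector of $\mathsf R$. Then
$|\mathsf Ry-y|\ge\frac2\pi|a\wedge y|$ for all $y$. Definition \ref{def4.1} and
\eqref{e5.7} yield
\begin{equation}\label{e5.9}
|a|^2\le CsX^2+O(\sigma^2),\qquad
|u-g-a\wedge\ub|\le C|a|^2+O(\sigma^2)\quad\mbox{on }\Sigma^-.
\end{equation}
Testing the equation for $\ub$ with $z$ gives
\[
2\int_A\nab\ub:\nab z=-\int_A|\nab\ub|^2|z|^2+2\int_{\p A}\p_\nu\ub\cdot u .
\]
Moreover $\int_{\Sigma^-}\p_\nu\ub\cdot(a\wedge\ub)=0$, because $\ub$ has zero
flux. Hence, with the constant $T_0:=2\int_{\p A}\p_\nu\ub\cdot g$,
\begin{equation}\label{e5.10}
\Bigl|2\int_A\nab\ub:\nab z-T_0\Bigr|\le CsX^2+O(\sigma^2).
\end{equation}
The term $q_e(u)$ in $X^2$ has not been used so far. So \eqref{e5.10} also holds
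with $\|\nab z\|_{L^2}^2$ in place of $X^2$, and thus
\begin{equation}\label{e5.11}
\bigl|E(u)-E(\ub)-T_0-\|\nab z\|_{L^2}^2\bigr|\le\tfrac12\|\nab z\|_{L^2}^2+O(\sigma^2).
\end{equation}

Now consider $G_1$, the functional with $\lambda$ replaced by $1$. Since $\ub$ is
smooth, $G_1(\ub)=E(\ub)$. With the constant $T_1:=\int_Vq_e(\ub)$, identity
\eqref{e2.1} gives
\begin{align*}
G_1(u)-E(\ub)=X^2-T_1&+2\int_A\nab\ub:\nab z-2\int_V\nab'\ub:\nab'z\\
&-2\int_{Z\setminus V}(D(u)-D(\ub))\cdot\nab\zeta .
\end{align*}
We have $|D(u)-D(\ub)|\le C(|\nab z|^2+|\nab z|+|z|)$. So the last integral is at
most $C\tau X^2+C\sqrt{\sigma\tau}\,(X+\|z\|_{L^2})$ in absolute value. By
\eqref{e5.7}, \eqref{e5.8}, \eqref{e5.10} and Young's inequality,
\begin{equation}\label{e5.12}
\bigl|G_1(u)-E(\ub)-T_0+T_1-X^2\bigr|\le\tfrac12X^2+O(\sigma\tau).
\end{equation}
Finally, $G_\lambda=\lambda G_1+(1-\lambda)E$. Put
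$\mathcal N(u):=\lambda X^2+(1-\lambda)\|\nab z\|_{L^2}^2$ and
$T:=E(\ub)+T_0-\lambda T_1$. Then \eqref{e5.11} and \eqref{e5.12} give
\begin{equation}\label{e5.13}
|G_\lambda(u)-T-\mathcal N(u)|\le\tfrac12\mathcal N(u)+O(\sigma\tau)
\qquad\forall u\in\cK .
\end{equation}

\medskip
{\em Step 3: A comparison map.}
We construct $u_*\in\cK$, equal to $g$ outside $V$, with
\begin{equation}\label{e5.14}
\int_{V_i}\bigl(|\p_e(u_*-\ub)|^2+q_e(u_*)\bigr)\le C\tau|V_i|,\qquad
\int_{V_i}|\nab u_*|^2\le C\sigma^{-3/4}|V_i| .
\end{equation}
It is obtained by filling each lens with thin parallel dipoles.

Let $w$ be a stereographic coordinate on $S^2$ which vanishes at the value of
$\ub$ at the center of $V_i$, and is holomorphic for the complex structure of
Lemma \ref{lem2.3}. With $\bar\p:=\p_1+i\p_2$,
\[
|\nab u|=\frac{2|\nab w|}{1+|w|^2},\qquad q_e(u)^{1/2}=\frac{2|\bar\p w|}{1+|w|^2}.
\]
The coordinate $w_0$ of $\ub$ satisfies $|w_0|\le C\ell$ and
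$|\bar\p w_0-a_0|\le C\ell$ in $V_i$, for some $a_0\in\C$ with $|a_0|\le C$. If
$|a_0|\le\tau$, we take $u_*=\ub$ in $V_i$. Suppose now that $|a_0|>\tau$.

Let $\Gamma$ be the $\mathbf Z^2$-periodic function with
$\Delta\Gamma=\sum_{k\in\mathbf Z^2}\delta_k-1$, and let
$P:=(\p_1-i\p_2)\Gamma$. This periodic function has simple poles at the lattice
points. Elsewhere $\bar\p P=-1$ and $|\nab P|\le C(1+|P|^2)$. Put
\[
\eps:=\tau^3\ell,\qquad
\psi:=\min\Bigl\{1,\frac{\tau(\ell_i-|x'|)-|x_3|}{\tau^2\ell}\Bigr\},\qquad
w:=w_0+a_0\eps\psi^2P(x'/\eps),
\]
and let $u_*$ be the map with coordinate $w$ in $V_i$. We have
$|\nab\psi|\le2/(\tau^2\ell)$ and $|\{\psi<1\}|\le C\tau|V_i|$. Away from the
poles,
\[
\bar\p w=(\bar\p w_0-a_0)+a_0(1-\psi^2)+a_0\eps P\,\bar\p(\psi^2),\qquad
\p_3(w-w_0)=a_0\eps P\,\p_3(\psi^2).
\]

Let $t:=|w-w_0|$ and $\alpha:=1/200$. Then $1+t^2\le2(1+|w|^2)$. Since
$\tau\eps\ge\sigma$, we have $(\tau\eps)^{-2\alpha}\le\tau^{-1}$. The function
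$|P|^{2-2\alpha}$ is locally integrable, so integrating first in $x_3$ shows that
\begin{equation}\label{e5.15}
\int_{V_i}\psi^{-4\alpha}|P(x'/\eps)|^{2-2\alpha}\,dx\le C|V_i| .
\end{equation}
Using $(1+t^2)^{-1}\le t^{-\alpha}$ and $\min\{1,t\}\le t^{1-\alpha}$, we obtain
\[
\frac{|a_0\eps P\,\nab(\psi^2)|}{1+t^2}+\min\{1,t\}
\le C\,\frac{(\eps|P|)^{1-\alpha}}{\tau^2\ell}\le C\sqrt\tau\,|P|^{1-\alpha}.
\]
The differential of the inverse stereographic projection is bounded and Lipschitz.
Hence
\[
|\p_e(u_*-\ub)|+q_e(u_*)^{1/2}\le C\bigl(\ell+1-\psi^2+\sqrt\tau\,|P|^{1-\alpha}\bigr),
\]
which gives the first bound in \eqref{e5.14}. The full gradient contains one
further term. Since $t/(1+t^2)\le t^{-\alpha}$, it satisfies
\[
\frac{|a_0|\psi^2|\nab P|}{1+t^2}\le C+C\,\frac{|P|}\eps\,\frac t{1+t^2}
\le C+C\eps^{-1}(\tau\eps\psi^2)^{-\alpha}|P|^{1-\alpha}.
\]
By \eqref{e5.15}, $\int_{V_i}|\nab u_*|^2\le C\eps^{-2}\tau^{-1}|V_i|$, and
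$\eps^2\tau=\sigma^{3/4}$. This is the second bound. The map $u_*$ is bounded, is
locally Lipschitz outside finitely many segments, and has a square integrable
gradient. So it belongs to $H^1$.

By \eqref{e5.14} and the choice of $\lambda$, $\mathcal N(u_*)\lesssim\sigma\tau$.
From now on $u$ is a minimizer. Then \eqref{e5.13} gives
$\mathcal N(u)\lesssim\sigma\tau$. Together with \eqref{e5.7} and \eqref{e5.9},
this yields
\begin{equation}\label{e5.16}
X^2+\|z\|_{L^2}^2+|a|^2\lesssim\sigma\tau,\qquad \|\nab z\|_{L^2}^2\lesssim\sigma^{1/4}.
\end{equation}

\medskip
{\em Step 4: Identifying the effect of the lenses.}
We have no useful bound for $J(u)$ in $V$. We therefore add a divergence-free
field and work with $\tilde J(u):=J(u)+\nab\zeta\times\nab u$. By \eqref{e5.5},
\[
\int_A(\tilde J(u)-\tilde J(\ub)):\nab\varphi=0\qquad\forall\varphi\in\cT .
\]
By \eqref{e4.2} and \eqref{e2.2},
\[
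\tilde J(u)-\tilde J(\ub)=
\begin{cases}
J'(z)+\bigl[z\wedge\nab z+\nab\zeta\times\nab z\bigr]&\mbox{in }A\setminus V,\\[2pt]
-J_e(\ub)+\bigl[J_e(u)+(u\wedge\p_ez+z\wedge\p_e\ub)\otimes e\bigr]&\mbox{in }V.
\end{cases}
\]
By \eqref{e5.16} and the bounds on $|V|$ and $|Z|$, both brackets have $L^1$-norm
$O(\sigma\sqrt\tau)$. By \eqref{e5.8} and \eqref{e5.16}, we also have
$|\int_VJ'(z):\nab\varphi|\lesssim\sigma\sqrt\tau\|\varphi\|_{C^2}$. Since the
sets $Q$ have diameter at most $\tau$, \eqref{e5.4} gives
\[
\Bigl|\int_VJ_e(\ub):\nab\varphi-\sigma\int_SJ_c:\nab\varphi\Bigr|
\le C\sigma\tau\|\varphi\|_{C^2}.
\]
Put $\eta:=z^T-\xi$. These estimates, with \eqref{e4.2} and \eqref{e5.1}, show
that
\[
|b(\eta,\varphi)|\lesssim(\delta+\sigma\sqrt\tau)\|\varphi\|_{C^2}\qquad\forall\varphi\in\cT .
\]
Moreover $\eta=O(\sigma^2)$ on $\Sigma^+$, and $\eta=a\wedge\ub+O(\sigma\tau)$ on
$\Sigma^-$ by \eqref{e5.9}. Lemma \ref{lem4.4} and the identity
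$|z-z^T|=|z|^2/2$ now give \eqref{e5.3}.

\medskip
{\em Step 5: Regularity away from the lenses.}
In $A\setminus\overline S$ we have $\zeta=0$, so $u$ minimizes the Dirichlet
energy on every ball in this set. On such a ball of radius $s/4$ the scaled energy
is at most $Cs^2+O(\sigma\tau)$. By Lemma \ref{lem2.2}, $u$ is smooth, with
$|\nab^ku|\le C_ks^{-k}$, in the $s/8$-neighborhood of $A'$. There $z$ is the
difference of two smooth solutions of \eqref{e1.1}, so it solves a homogeneous
linear elliptic system. Interior estimates give
$\|z\|_{C^3(A')}\lesssim\|z\|_{L^2}$. With \eqref{e5.16} this proves \eqref{e5.2}.
\end{proof}

\section{Joining two harmonic maps across a shell}\label{sec-6}

The following notion describes two harmonic maps which, to first order, would fit
together if the conductivity of $S$ were lowered by about $\sigma$.

\begin{definition}\label{def6.1}
Two smooth harmonic maps $u^\pm:\overline A\to S^2$ with zero flux form a
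{\em $\sigma$-joint} on $A$, with reference map $\ub$, if the following holds.
There are smooth tangent fields $\beta^\pm$ on $\overline A$, a Lipschitz tangent
field $\beta$ equal to $\beta^-$ for $r<R-s$ and to $\beta^+$ for $r>R+s$, and a
measurable $c:S\to[\frac12,\frac32]^\cE$, such that
\begin{itemize}
\item[{\rm (i)}] $\|\beta^\pm\|_{C^3(A)}\le s^{-1}$ and
$\|u^\pm-\ub-\sigma\beta^\pm\|_{C^3(A)}\le s^6\sigma$;
\item[{\rm (ii)}] the distribution $f_0:=\cL\beta-\Div(1_SJ_c)$ is a bounded
function on $A$, and $\|f_0\|_{C^1(\overline S)}\le s^3$.
\end{itemize}
\end{definition}

\subsection{Splitting a joint}\label{sec-6.1}
Put
\[
s':=s/8,\qquad \sigma':=s^6\sigma,\qquad R^\pm:=R\pm\tfrac52s,\qquad A^\pm:=A(R^\pm,4s').
\]
The shells $A^\pm$ lie in $A'$, at distance $s/2$ from its boundary. Since
$s\le2^{-N}$, the pair $(s',\sigma')$ again satisfies \eqref{e4.1}.

\begin{lemma}\label{lem6.2}
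Let $(u^-,u^+)$ be a $\sigma$-joint on $A$ with a $2\Lambda$-regular reference map
$\ub$. Then there is a weakly harmonic map $u^0:A\to S^2$ such that $(u^-,u^0)$
is a $\sigma'$-joint on $A^-$ with reference map $u^-$, and $(u^0,u^+)$ is a
$\sigma'$-joint on $A^+$ with reference map $u^+$. Moreover,
\begin{equation}\label{e6.1}
\|\nab(u^0-\ub)\|_{L^2(A)}^2\lesssim\sigma^{1/4},\qquad
\|u^\pm-\ub\|_{C^{k_0}(A^\pm)}\le\sqrt\sigma .
\end{equation}
\end{lemma}

\begin{proof}
By (i), $\|u^\pm-\ub\|_{C^3}\le2\sigma/s$. Interior estimates for the difference
of two harmonic maps give the second bound in \eqref{e6.1}, as $N$ is large
compared with $k_0$. The rest takes three steps.

\medskip
{\em Step 1: The reserves.}
With the fields of Lemma \ref{lem4.2}, let
\[
\Xi^\pm[\ub]:=\beta_{R^\pm-s'}[\ub]-\beta_{R^\pm+s'}[\ub].
\]
We claim that it suffices to find a weakly harmonic $u^0$ which satisfies
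\eqref{e6.1}, is smooth with zero flux on $\overline{A^\pm}$, and satisfies
\begin{equation}\label{e6.2}
\bigl\|u^0-u^\pm\pm\sigma'\,\Xi^\pm[\ub]\bigr\|_{C^3(A^\pm)}\le\tfrac12(s')^6\sigma' .
\end{equation}
Indeed, $\Xi^\pm[\ub]$ and $\Xi^\pm[u^\pm]$ differ by at most $C\sqrt\sigma$ in
$C^3(A^\pm)$. On $A^-$, with reference map $u^-$, take
\[
\beta:=1_{\{r>R^--s'\}}\beta_{R^--s'}[u^-]-1_{\{r>R^-+s'\}}\beta_{R^-+s'}[u^-],
\]
together with $\beta^-=0$, $\beta^+=\Xi^-[u^-]$ and $c_e=1$. Then (i) follows from
\eqref{e6.2}. The field $\beta$ is continuous, and $\p_r\beta$ jumps by $\p_ru^-$
and by $-\p_ru^-$ on the two spheres. So the surface terms of $\cL\beta$ are
exactly those of $\Div(1_{A(R^-,s')}J(u^-))$, and (ii) follows from Lemmas
\ref{lem2.3} and \ref{lem4.2}. On $A^+$ we use the analogous field minus
$\Xi^+[u^+]$.

\medskip
{\em Step 2: Absorbing the errors.}
Return to the fields $\beta,\beta^\pm$ and the weights $c$ of the given joint. Put
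\[
y^\pm:=(u^\pm-\ub)^T\mp\sigma'\,\Xi^\pm[\ub],\qquad \delta_1:=s^M\sigma'+\sigma^2 .
\]
Then $\|y^\pm-\sigma\beta^\pm\|_{C^3}\le Cs^6\sigma$. By \eqref{e4.2} and Lemma
\ref{lem4.2}, $\cL y^\pm=O(\delta_1)$. The maps $u^\pm$ and $\ub$ have zero flux,
and the flux of $J'(\beta_\rho)$ through $\{r=\rho\}$ equals that of $\ub$. So the
flux of $J'(y^\pm)$ through every sphere in $\overline A$ is $O(\delta_1)$ as
well. Define
\[
\xi_0:=\sigma\beta+(1-\chi)(y^--\sigma\beta^-)+\chi(y^+-\sigma\beta^+),\qquad
f:=\cL\xi_0-\sigma\Div(1_SJ_c).
\]
The field $\xi_0$ equals $y^-$ for $r<R-s$ and $y^+$ for $r>R+s$. By (ii), $f$ is
a bounded function and $\|f\|_{C^1(\overline S)}\le Cs^3\sigma$. By Lemma
\ref{lem2.3} it is tangent. Outside $S$ we have $f=O(\delta_1)$, and the
divergence theorem on $A$ then gives $\int_Sf=O(\delta_1)$.

For $a\in\R^3$ we have $a\cdot\int_Sa^T=\int_S|a\wedge\ub|^2\ge s|a|^2/\Lambda$.
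Hence there is a vector $a=O(\delta_1)$ with $\int_S(f-a^T)=0$. For $M$ large,
$\|f-a^T\|_{C^1(\overline S)}\le Cs^3\sigma$. Lemma \ref{lem4.3}, applied to
$f-a^T$, gives a field $v$ and weights $c'$ with $|c'|\le Cs\sigma$. Put
\[
\xi:=\xi_0+1_Sv,\qquad \tilde c:=c+c'/\sigma .
\]
The weights $\tilde c_e$ lie in $[\frac14,2]$, and
$\cL\xi-\sigma\Div(1_SJ_{\tilde c})$ is a function of size $O(\delta_1)$. The flux
of $J'(\xi)$ through $\Sigma^-$ is $O(\delta_1)$. Thus \eqref{e5.1} holds for
$\xi$ and $\tilde c$ with $\delta=O(\delta_1)$. Let $u^0$ be the map given by
Theorem \ref{thm5.1}.

\medskip
{\em Step 3: Verifying \eqref{e6.2}.}
On the component of $A'$ which contains $A^\pm$, let
$\eta:=u^0-u^\pm\pm\sigma'\,\Xi^\pm[\ub]$. There $\eta=u^0-\ub-\xi+O(\sigma^2)$.
By \eqref{e5.3}, $\eta$ is $O(\delta_1+\sigma\sqrt\tau)$ when tested against
functions with support in $A'$ and $C^1$-norm at most one.

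Since $u^0$, $u^\pm$ and $\ub$ are harmonic, $\cJ(u^0-\ub)$ and $\cJ(u^\pm-\ub)$
are quadratic in the differences and their gradients. By \eqref{e5.2} and Lemma
\ref{lem4.2}, $\|\cJ\eta\|_{C^2(A')}\lesssim\sigma\tau+s^M\sigma'$. Interior
elliptic estimates now give
\[
\|\eta\|_{C^3(A^\pm)}\le Cs^{-\kappa}\bigl(s^M\sigma'+\sigma\sqrt\tau\bigr).
\]
Let $\kappa$ be the largest exponent hidden in the symbols $\lesssim$ and $O$ so
far. It does not depend on $M$, so we may fix $M:=\kappa+7$. Then \eqref{e6.2}
holds for $N$ large.
\end{proof}

\subsection{Passing to the limit}\label{sec-6.2}

\begin{theorem}\label{thm6.3}
Let $R=1$ and assume \eqref{e4.1}. Let $(u^-,u^+)$ be a $\sigma$-joint on $A$ with
a $\Lambda$-regular reference map $\ub$. Then there is a weakly harmonic map
$u\in H^1(A,S^2)$ with $u=u^\pm$ near $\Sigma^\pm$ and
$\|\nab(u-\ub)\|_{L^2(A)}\le1$.
\end{theorem}

\begin{proof}
Let $s_j:=8^{-j}s$, $\sigma_0:=\sigma$ and $\sigma_{j+1}:=s_j^6\sigma_j$. Apply
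Lemma \ref{lem6.2} repeatedly. At stage $j$ we have $2^j$ joints with parameters
$(s_j,\sigma_j)$ on disjoint shells. By \eqref{e6.1} their reference maps differ
from $\ub$ by at most $\sum\sqrt{\sigma_k}\le2\sqrt\sigma$ in $C^{k_0}$. They have
zero flux, so they are $2\Lambda$-regular, and the iteration never stops.

Define $u_j:A\to S^2$ as follows. On each shell of stage $j$, interpolate between
the two maps of the joint with the cutoff function $\chi$ of that shell, and
normalize. Between two consecutive shells, use the weakly harmonic map which their
joints have in common. Inside the first shell use $u^-$, and outside the last one
use $u^+$. These definitions agree on open sets.

The divergence of $J(u_j)$ vanishes outside the shells of stage $j$, and is
bounded by $Cs_j^{-\kappa}\sigma_j$ inside them. So it tends to zero. The maps
$u_{j+1}$ and $u_j$ differ only in these shells, and by \eqref{e6.1}
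\[
\|\nab(u_{j+1}-u_j)\|_{L^2}\le C2^js_j^{-\kappa}\sigma_j^{1/8}.
\]
Since $\sigma_j\le s_j^N$, the sum of these numbers and of
$\|\nab(u_0-\ub)\|_{L^2}$ is at most one. Hence $u_j$ converges in $H^1$. The limit
is weakly harmonic by Lemma \ref{lem2.1}, and it equals $u^\pm$ where
$\pm(r-1)>3s$.
\end{proof}

\section{Weakly harmonic maps with compact support}\label{sec-7}

In this section $O(\cdot)$ has its usual meaning, and $C$ denotes constants which
do not depend on the parameters that are being varied.

\subsection{Construction of a cell}\label{sec-7.1}

\begin{theorem}\label{thm7.1}
There are constants $\mu,\delta_*,E_*>0$ and a harmonic function $\Theta$ on
$\{r>\frac12\}$, with $\Theta=\mu x_3/r^3+O(r^{-3})$ at infinity, which have the
following property. For every harmonic function $h$ on $B_2$ with
$|\nab h|\le\delta_*$ there is a weakly harmonic map $u:B_2\to S^2$ such that
\[
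u=\gamma(\Theta+h)\quad\mbox{in }B_2\setminus B_1,\qquad \int_{B_1}|\nab u|^2\le E_* .
\]
\end{theorem}

\begin{proof}
We first join $U$ to an exterior field which contains a certain linear term. We
then let two copies of $U$ supply this term to each other.

\medskip
{\em Step 1: Choosing the parameters.}
Fix $n>5N(N+6)$ for which Theorem \ref{thm3.1} holds. For a large number $K$ put
\[
\theta_0(x):=\Theta_0(Kx),\quad \mu_K:=\mu_0K^{-2},\quad
\Lambda:=K^5,\quad s:=\Lambda^{-N},\quad \sigma:=s^N,\quad R:=1 .
\]
On $\{\frac12\le r\le2\}$ we have $\theta_0=\mu_K(x_3/r^3+O(K^{-1}))$ with all
derivatives. Let $\ub:=\gamma(\theta_0)$. Since $\theta_0$ is odd in $x_3$, this
map has zero flux. It satisfies $|\nab\ub|\ge c\mu_K$ and
$\int_{|x|=r}|a\wedge\ub|^2\ge c\mu_K^2|a|^2$. Hence it is $\Lambda$-regular for
large $K$.

The map $u^-(x):=U(Kx)$ has zero flux, because $U$ is weakly harmonic in all of
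$\R^3$. By \eqref{e3.1} and the choice of $n$, for large $K$,
\[
\|u^--\ub\|_{C^3(A)}\le CK^{-n}\le s^6\sigma .
\]

\medskip
{\em Step 2: The initial joint.}
Let $\vartheta>0$ be a small absolute constant. Let $h$ be harmonic in $B_2$ with
\begin{equation}\label{e7.1}
|\nab(h+4s\sigma\mu_Kx_3)|\le\vartheta s\sigma\mu_K ,
\end{equation}
and assume at first that $h(0)=0$. We claim that $u^-$ and
$u^+:=\gamma(\theta_0+h)$ form a $\sigma$-joint. Clearly $u^+$ has zero flux.

Put $k:=h/\sigma$. Let $t(r)$ increase linearly from $0$ to $1$ on $[1-s,1+s]$ and
be constant elsewhere. Take
\[
\beta^-:=0,\qquad \beta^+:=k\,\gamma'(\theta_0),\qquad \beta:=t\beta^+ .
\]
Then (i) of Definition \ref{def6.1} holds, and $J'(\beta)=(0,1,0)\otimes\nab(tk)$.
Solve $\Delta_{S^2}g=(1+s)^2\p_rk((1+s)\omega)$, which is possible because $k$ is
harmonic in $B_2$. The field
\[
Y:=t\,r^{-2}(\Delta_{S^2}g)\,\omega-(2sr)^{-1}\nab_{S^2}g
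\]
is divergence free in $S$. Its radial component is $0$ at $r=1-s$ and $\p_rk$ at
$r=1+s$. With $P:=\nab(tk)-Y$ on $S$ we therefore have $\Delta(tk)=\Div(1_SP)$ in
$A$.

If $k=-4s\mu_Kx_3$, then $g=2s(1+s)^2\mu_K\omega_3$ and
\[
P=\mu_K\bigl(-2\omega_3\,\omega+\nab_{S^2}\omega_3+O(s)\bigr)
=\mu_K\bigl(\nab(x_3/r^3)+O(s)\bigr).
\]
In general $P$ is linear in $k$ and $|P|\le Cs^{-1}\sup_{B_2}|k|$. So \eqref{e7.1}
gives
\[
|P-\nab\theta_0|\le\bigl(C\vartheta+O(K^{-1})\bigr)|\nab\theta_0| ,
\]
with an absolute constant $C$. The tensor field $(0,1,0)\otimes(P-\nab\theta_0)$
is tangent and orthogonal to $\nab\ub$. By Lemma \ref{lem2.3},
$(0,1,0)\otimes P=J_c$ with $|c_e-1|\le\frac12$, provided $\vartheta$ is small and
$K$ is large. Thus (ii) holds with $f_0=0$, and the claim is proved.

Theorem \ref{thm6.3} now gives a weakly harmonic map on $B_2$ which equals $U(Kx)$
for $r<1-4s$ and $\gamma(\theta_0+h)$ for $r>1+4s$. Its energy is bounded
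independently of $h$. Rotating the target about $(0,1,0)$, we obtain such an
extension of $\gamma(\theta_0+h)$ also when $h(0)\ne0$.

\medskip
{\em Step 3: Pairing two copies.}
Let $L:=(2s\sigma)^{-1/3}$ and $e_3:=(0,0,1)$. For $x\in B_2$,
\[
\nab\theta_0(x\pm Le_3)=-2\mu_KL^{-3}\bigl(e_3+O(L^{-1})\bigr)
=-4s\sigma\mu_K\bigl(e_3+O(L^{-1})\bigr).
\]
We now fix $K$ so large that both functions $\theta_0(\cdot\pm Le_3)$ satisfy
\eqref{e7.1} with $\vartheta/2$ in place of $\vartheta$. Put
\[
\Theta(x):=\theta_0\bigl(L(x-\tfrac12e_3)\bigr)+\theta_0\bigl(L(x+\tfrac12e_3)\bigr),
\quad \mu:=2\mu_KL^{-2},\quad \delta_*:=\tfrac12\vartheta s\sigma\mu_KL .
\]
If $|\nab h|\le\delta_*$, then Step 2, after rescaling, applies to
$\gamma(\Theta+h)$ in each of the two balls $B_{2/L}(\pm\frac12e_3)$. This gives
the required map.
\end{proof}

For $y\in\R^3$ and $\bm\in\R^3\setminus\{0\}$, let $\ell:=(|\bm|/\mu)^{1/2}$ and
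choose a rotation $\mathsf R$ with $\mathsf R\bm=|\bm|e_3$. Put
$\Theta_{y,\bm}(x):=\Theta(\mathsf R(x-y)/\ell)$ for $|x-y|\ge\ell$, and
$\Theta_{y,\bm}:=0$ in $B_\ell(y)$. We call $B_\ell(y)$ a {\em cell} with
{\em moment} $\bm$. Outside the cell,
\begin{equation}\label{e7.2}
\Bigl|\Theta_{y,\bm}-\frac{\bm\cdot(x-y)}{|x-y|^3}\Bigr|\le\frac{C|\bm|\ell}{|x-y|^3},
\qquad |\nab\Theta_{y,\bm}|\le\frac{C|\bm|}{|x-y|^3}.
\end{equation}
Cells with zero moment are omitted in what follows.

\begin{corollary}\label{cor7.2}
There is $c_*>0$ with the following property. Consider finitely many cells such
that the balls $B_{3\ell_i}(y_i)$ are disjoint and
\begin{equation}\label{e7.3}
\ell_i\sum_{j\ne i}\frac{|\bm_j|}{|y_i-y_j|^3}\le c_*\qquad\mbox{for all }i .
\end{equation}
Then there is a weakly harmonic map $u:\R^3\to S^2$ which equals
$\gamma(\sum\Theta_{y_i,\bm_i})$ outside the cells and satisfies
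$\|\nab u\|_{L^2(\R^3)}\le C\sum\ell_i^{1/2}$.
\end{corollary}

\begin{proof}
By \eqref{e7.2} and \eqref{e7.3}, the sum over $j\ne i$ is harmonic in
$B_{2\ell_i}(y_i)$, with gradient at most $\delta_*/\ell_i$ if $c_*$ is small. So
Theorem \ref{thm7.1}, rescaled, fills the $i$th cell with energy at most
$E_*\ell_i$. Outside its cell, $\nab\Theta_{y_i,\bm_i}$ has $L^2$-norm
$C\ell_i^{1/2}$.
\end{proof}

\subsection{Cancelling the far field}\label{sec-7.2}

\begin{theorem}\label{thm7.3}
Let $\theta\in C_0^\infty(B_1)$ and $\eps>0$. There is a weakly harmonic map
$u\in H^1_{\rm loc}(\R^3,S^2)$ with $u=\bp$ outside $B_1$ and
$\|u-\gamma(\theta)\|_{L^2(B_1)}<\eps$.
\end{theorem}

\begin{proof}
Choose $a\in(0,\frac12)$ so that $\theta$ is supported in $B_{1-a}$. Put
$R_k:=1-2^{-k}a$ for $k\ge0$, and $\rho_k:=(R_{k-1}+R_k)/2$ for $k\ge1$. We place
cells in generations $k=0,1,2,\dots$, and write $\theta^{(k)}$ for the sum of the
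functions $\Theta_{y,\bm}$ of generations $0$ to $k$. Constants may depend on
$\theta$ and $a$.

\medskip
{\em Step 1: Generation zero.}
We have
\[
\theta(x)=\frac1{4\pi}\int\frac{\nab\theta(y)\cdot(x-y)}{|x-y|^3}\,dy .
\]
For small $h_0$, place a cell with moment $h_0^3\nab\theta(y)/(4\pi)$ at each
point $y\in h_0\mathbf Z^3$. These cells have radii $O(h_0^{3/2})$, and
$\sum|\bm_i|\le C$. The kernel above is locally integrable and is smooth away from
the diagonal. So the convergence of Riemann sums and \eqref{e7.2} show that, as
$h_0\to0$,
\begin{equation}\label{e7.4}
\|\theta^{(0)}-\theta\|_{L^1(B_1)}\to0,\qquad
\delta_1:=h_0+\sup_{r\ge\rho_1}|\theta^{(0)}|\to0 .
\end{equation}
Put $\delta_{k+1}:=\delta_k^{25/24}$ and $h_k:=\delta_k^{1/12}$ for $k\ge1$. For
fixed $C,\alpha>0$,
\begin{equation}\label{e7.5}
\sum_{k\ge1}C^k\delta_k^\alpha\to0\qquad\mbox{as }h_0\to0 .
\end{equation}

\medskip
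{\em Step 2: The later generations.}
Let $k\ge1$, and suppose that $\theta^{(k-1)}$ is harmonic and bounded by
$\delta_k$ in $\{r>\rho_k\}$. It decays like $r^{-2}$, so its radial derivative
has mean zero on $\p B_{R_k}$. Write this derivative as the surface Laplacian of a
function $g$. Green's formula gives, for $|x|>R_k$,
\[
\theta^{(k-1)}(x)=\int_{\p B_{R_k}}\frac{P(y)\cdot(x-y)}{|x-y|^3}\,dS(y),\qquad
P:=\frac1{4\pi}\bigl(\theta^{(k-1)}\omega+\nab_{\rm tan}g\bigr),
\]
and $|P|\le C2^k\delta_k$.

Partition the sphere into at most $Ch_k^{-2}$ pieces of diameter at most $h_k$,
with marked points at mutual distance at least $h_k/C$. At each marked point place
a cell whose moment is minus the integral of $P$ over the piece. Then
\begin{equation}\label{e7.6}
|\bm_i|\le C2^k\delta_kh_k^2,\qquad \ell_i\le C(2^k\delta_k)^{1/2}h_k .
\end{equation}
By \eqref{e7.5}, for small $h_0$ the radii $\ell_i$ are much smaller than $h_k$,
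and $h_k$ is much smaller than $2^{-k}a$. By \eqref{e7.2}, in $\{r>\rho_{k+1}\}$
\[
|\theta^{(k)}|\le C\,2^k\delta_k\cdot8^kh_k\le\delta_{k+1}.
\]
This closes the induction.

\medskip
{\em Step 3: Passing to the limit.}
For small $h_0$ all the balls $B_{3\ell_i}(y_i)$ are disjoint. Let us check
\eqref{e7.3}. Generation zero contributes at most $C|\log h_0|$ to the sum at one
of its own centers, and at most $C$ at any other center. Generation $k\ge1$
contributes at most $C2^k\delta_k/h_k$ at one of its own centers, and at most
$C16^k\delta_k$ at any other. By \eqref{e7.5} and the bounds on the radii,
\eqref{e7.3} holds for small $h_0$.

Let $u_k$ be the map which Corollary \ref{cor7.2} gives for generations $0$ to
$k$. By \eqref{e7.6}, generation $k\ge1$ contributes at most $C2^k\delta_k^{1/8}$
to $\sum\ell_i^{1/2}$. Hence, for fixed $h_0$, the energies of the $u_k$ are
bounded. A subsequence converges weakly in $H^1_{\rm loc}(\R^3)$, and the limit
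$u$ is weakly harmonic by Lemma \ref{lem2.1}. Outside $B_1$ we have
$u_k=\gamma(\theta^{(k)})\to\bp$, so $u=\bp$ there.

Finally, let $h_0\to0$. The total volume of all cells tends to zero, and
\[
\sum_{k\ge1}\|\theta^{(k)}-\theta^{(k-1)}\|_{L^1(B_1)}\le C\sum_{k\ge1}2^k\delta_k\to0 .
\]
Together with \eqref{e7.4}, this shows that $u\to\gamma(\theta)$ in measure, and
therefore in $L^2(B_1)$.
\end{proof}

\subsection{Proofs of the main results}\label{sec-7.3}

{\em Proof of Theorem \ref{thm1.1}.}
By Lebesgue's differentiation theorem and Vitali's covering theorem, $v$ can be
approximated in $L^2(\Omega)$ by maps which are constant on each of finitely many
disjoint closed balls in $\Omega$ and equal $\bp$ elsewhere. Each of these
constants lies on a great circle through $\bp$. After a rotation of the target and
a similarity of the domain, it is thus an $L^2$-limit, on its ball, of maps
$\gamma(\theta)$ with $\theta\in C_0^\infty(B_1)$.

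Apply Theorem \ref{thm7.3} to each ball. Each resulting map is weakly harmonic in
$\R^3$ and equals $\bp$ outside its own ball. Since the closed balls are disjoint,
these maps combine into one weakly harmonic map with the required properties.
\endproof

\medskip
{\em Proof of Corollary \ref{cor1.2}.}
Theorem \ref{thm1.1}, with $\Omega=B_1$, $v=-\bp$ and $\eps$ small, gives a
nonconstant weakly harmonic map $u$ which equals $\bp$ outside $B_1$. For $t<1$
the map $u(\cdot/t)$ has the same properties and has energy $tE(u)$. This proves
(i).

If $m\ge3$ and $d\ge2$, regard $u(x_1,x_2,x_3)$ as a map from $\R^m$ into an
equator $S^2\subset S^d$. It is weakly harmonic and nonconstant, and it is
constant on an open set. If $m\le2$, weakly harmonic maps are smooth \cite{He} and
\cite{Sa} applies. If $d=1$, the field $u_1\nab u_2-u_2\nab u_1$ has zero
divergence and zero curl. It is therefore analytic, and it vanishes identically if
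it vanishes on an open set. This proves (ii).
\endproof

\begin{remark}\label{rem7.1}
(a). By Lemma \ref{lem2.1}, the energies in Theorem \ref{thm1.1} cannot stay
bounded as $\eps\to0$ unless $v$ is itself weakly harmonic.

(b). The maps of Corollary \ref{cor1.2} (i) are time-independent weak solutions of
the harmonic map heat flow, the Landau-Lifshitz equation and the wave map
equation. So in three space dimensions, small energy does not force weak solutions
of these equations to decay to a constant.

(c). For $m\ge4$ our examples are constant outside a cylinder. We make no claim
about compact support in those dimensions.
\end{remark}

\end{document}
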